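\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,total={160mm,250mm}]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\sS}{\mathsf S}
\newcommand{\sL}{\mathsf L}
\newcommand{\sD}{\mathsf D}
\newcommand{\sk}{\mathsf k}
\newcommand{\pp}{\mathsf p}
\newcommand{\cc}{\mathsf c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
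\newcommand{\dd}{\mathrm d}
\newcommand{\ic}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Logarithmic correction in the dynamical bead model]
{The logarithmic correction to diffusion in the dynamical bead model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The dynamical bead model of Cannizzaro, Giles and Toninelli is a reversible
$(2+1)$-dimensional interface made of interlaced reflecting Brownian motions.
We determine the rate at which it approaches the additive stochastic heat
equation. For every slope parameter $\gamma\in(-1,1)$, its two-point function at
spatial scale $1/\eps$ differs from the diffusive prediction by
$O(\eps^2\log(1/\eps))$, uniformly in time. This order is attained, and we
compute the correction exactly. We also couple the height field to the solution
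of the stochastic heat equation with an error of order
$\eps\sqrt{\log(1/\eps)}$, again with an exact constant. The proofs rest on an
explicit corrector for the hard-core interaction.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the speed at which the dynamical bead model, introduced in
\cite{CGT}, becomes linear and Gaussian at large scales. The question belongs to
the study of reversible interface motion initiated in \cite{Spo}. We first
describe the setting informally. Precise statements are in
Section~\ref{sec:model}.

\subsubsection*{The dynamical bead model.}
Beads sit on the vertical lines of $\Z\times\R$, and those on adjacent lines
interlace. Each bead is driven by its own Brownian motion and is reflected at
its four neighbours. Counting beads defines a height function. Cannizzaro, Giles
and Toninelli \cite{CGT} constructed this process in each of Boutillier's Gibbs
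measures $\bP_\gamma$ \cite{Bou}. They computed the second spatial moments of
its two-point function $S_t$, and found those of a heat kernel with diffusivity
\begin{equation}\label{eq:D}
D=\begin{pmatrix}1/\sigma^2&\gamma/\sigma\\ \gamma/\sigma&1\end{pmatrix},
\qquad \sigma=\sqrt{1-\gamma^2}.
\end{equation}
On this basis they conjectured that the rescaled height converges to the
solution of
\begin{equation}\label{eq:SHE}
\partial_t\phi=\cA\phi+\pi^{-1/2}\xi,\qquad \cA=\tfrac12\nabla\cdot D\nabla ,
\end{equation}
where $\xi$ is a space-time white noise.

\subsubsection*{Interface models, mode coupling and random matrices.}
For Ginzburg--Landau interfaces with smooth uniformly convex potential, limits
like \eqref{eq:SHE} were obtained in \cite{GOS,AW}. Rates for the hydrodynamic
limit are given in \cite{AD}, and degenerate convex potentials are treated in
\cite{Dar}. These works do not cover hard-core interactions. In the physics
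literature, corrections to diffusion are attributed to the coupling between
hydrodynamic modes; see \cite{Del} for a review. A rigorous tool in that
direction is the second-order Boltzmann--Gibbs principle \cite{GJ}. It relies on
a precise equivalence of ensembles, which we do not have for the critical
measures $\bP_\gamma$.

We use instead the link with random matrices. Najnudel and Vir\'ag \cite{NV}
showed that each line of $\bP_\gamma$ is a level set of a randomly weighted
Stieltjes transform of the previous line. We integrate by parts in the weights.
This is close in spirit to the dynamical loop equations of Gorin and Huang
\cite{GH}. It produces a doubly stochastic matrix, which is the bulk analogue of
the matrix of squared overlaps between eigenvectors of consecutive minors,
studied in \cite{AA,BDA}.

\subsubsection*{Our results.}
Theorem~\ref{thm:S} passes from the second moments of $S_t$ to the whole
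function. It gives the optimal error in the approximation by the heat kernel,
and identifies the next term of the expansion, which carries a logarithm.
Theorem~\ref{thm:SHE} is the corresponding quantitative form of the conjecture
\eqref{eq:SHE}. To our knowledge, no rate of convergence was known for this
model.

Several classical ideas enter the proofs. We use resolvent norms as in
\cite{KV}, and quadratic test functions for their lower bound as in
\cite{LQSY}. We also use Nash's argument for heat kernel decay \cite{Nash}, and
the positivity of the linearised dynamics that underlies the
Helffer--Sj\"ostrand representation \cite{HS,GOS}. The main new ingredient is
Proposition~\ref{prop:corr}. It writes the nonlinear part of the drift as the
divergence of an explicit vector field, whose norm turns out to be
asymptotically minimal.

\subsection{Notation}
We write $F_\infty=\Z\times\R$ and $x=(\ell,y)$, and $\dd x$ for counting
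measure times Lebesgue measure. On $F_\infty$, $\nabla_1$ and $\nabla_1^-$ are
the forward and backward differences in $\ell$, and
$\nabla_2=\nabla_2^-=\partial_y$. We set $\hat f(p)=\int e^{-ip\cdot x}f(x)\dd x$,
both on $\R^2$ and on $F_\infty$; in the second case $\hat f$ is periodic in
$p_1$. The $L^2$ norm of a function of $x$ is $\|f\|$, and the $L^k$ norm of a
random variable is $\|\cdot\|_k$. A random variable is $O_*(a)$ if its $L^k$ norm
is at most $C_ka$ for every $k<\infty$. Constants may depend on $\gamma$ and on
fixed test functions.

\section{The model and main results}\label{sec:model}

\subsection{The static bead model}
A configuration $\omega\subset F_\infty$ is a family of locally finite sets
$\omega_\ell\subset\R$, unbounded in both directions, such that $\omega_\ell$
and $\omega_{\ell+1}$ strictly interlace. We also view $\omega$ as a counting
measure. Fix $\gamma\in(-1,1)$ and put $\theta(k)=\gamma+i\sigma k$. Then
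$\bP=\bP_\gamma$ is the determinantal process with kernel $K(x-x')$, where
\begin{equation}\label{eq:K}
K(\ell,y)=\int_{|k|\le1}e^{-iyk}\theta(k)^\ell\frac{\dd k}{2\pi}\quad(\ell\ge0),
\qquad
K(\ell,y)=-\int_{|k|>1}e^{-iyk}\theta(k)^\ell\frac{\dd k}{2\pi}\quad(\ell<0).
\end{equation}
Each line is a sine process of density $1/\pi$. Given the beads outside a box,
those inside are uniform on the polytope defined by interlacing \cite{Bou}. The
law $\bP$ is invariant under translations, and also under the reflection
$x\mapsto-x$, which transposes the kernel. We write $\E^0$ for the Palm
expectation, given a bead at the origin.

The height function $h$ is defined up to a constant by $\nabla_2h=\omega$ and
$\nabla_1h\in\{\pm\frac12\}$. Let $\tilde h$ be $h$ minus the linear function
with the same mean gradient, and let $\tilde\omega=\nabla_2\tilde h$. For a
rapidly decaying $f$ on $F_\infty$ with $\int f=0$ we set
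\[
X(f)=\int f(x)\tilde h(x)\,\dd x .
\]

\subsection{The dynamics and its two-point function}
We use the following results of \cite{CGT}. A \emph{box} is a set
$B=\{-L,\dots,L\}\times[-s,s]$, and $F_L$ is the box with $s=L$.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} The dynamics in $B$ freezes the beads outside $B$ and moves the
others by normally reflected Brownian motion in their polytope. For fixed
driving noise, the trajectories are nondecreasing functions of the initial
positions and of the walls \cite[Proposition 3.2, Theorem 3.5]{CGT}.
\item\label{D2} Started from $\bP$, the dynamics in $F_L$ converges locally as
$L\to\infty$, and is almost surely eventually constant on bounded space-time
sets. The limit $(\eta_t)$ is the dynamical bead model. It is stationary,
reversible and translation invariant \cite[Theorem 2.9, Corollary 4.2]{CGT}.
\item\label{D3} The distributions
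$S_{t,ij}(x)=\mathbb E[(\nabla_ih(\eta_t,x)-\nabla_ih(\eta_0,x))\nabla_jh(\eta_0,0)]$
have the form $S_{t,ij}[\varphi]=\int u_t(-x)\nabla_j\nabla_i^-\varphi(x)\dd x$,
where $u_t$ decays faster than any power \cite[Section 5.1]{CGT}. The two-point
function is $S_t=\pi\sum_{ij}D_{ij}S_{t,ij}$. It satisfies
$S_t[x_Ix_J]=tD_{IJ}$, or equivalently $\int u_t=t/(2\pi)$
\cite[Theorem 2.13]{CGT}.
\end{enumerate}

\subsection{Main results}
Both theorems involve the quantity
\[
\varrho_\eps=\frac{\eps^2\log(1/\eps)}{4(1-\gamma^2)} .
\]

\begin{theorem}\label{thm:S}
Let $\gamma\in(-1,1)$ and let $\varphi$ be a Schwartz function on $\R^2$. There
is $C<\infty$ such that, for all $t>0$ and $\eps\in(0,\frac12]$,
\begin{equation}\label{eq:unif}
\big|S_{t/\eps^2}[\varphi(\eps\,\cdot)]-(e^{t\cA}\varphi-\varphi)(0)\big|
\le C\min(1,t)\,\eps^2\log(1/\eps).
\end{equation}
Moreover, for every fixed $t>0$, as $\eps\to0$,
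\begin{equation}\label{eq:second}
S_{t/\eps^2}[\varphi(\eps\,\cdot)]=(e^{t\cA}\varphi-\varphi)(0)
+\varrho_\eps\,\big(t\cA e^{t\cA}\partial_1^2\varphi\big)(0)+o(\varrho_\eps).
\end{equation}
\end{theorem}

The identity $S_T[x_Ix_J]=TD_{IJ}$, which is an input to our proof, corresponds
to $t=\eps^2T$ and $\eps\to0$ in \eqref{eq:unif}. By \eqref{eq:second}, the rate
in \eqref{eq:unif} cannot be improved for any $\gamma$.

For the second result, call $f$ a \emph{test function} if it is real and
$\hat f\in C_c^\infty(\R^2\setminus\{0\})$. For small $\eps$, the restriction of
$f(\eps\,\cdot)$ to $F_\infty$ has integral zero. Define
\[
h^\eps_t(f)=X(\eps^2f(\eps\,\cdot))(\eta_{t/\eps^2}),\qquad
\phi_t(f)=\pi^{-1/2}\int_{-\infty}^t\xi\big(\dd s,e^{(t-s)\cA}f\big).
\]
Thus $\phi$ is the stationary solution of \eqref{eq:SHE}.

\begin{theorem}\label{thm:SHE}
Let $\gamma\in(-1,1)$. For each small $\eps$ there is a coupling of $\eta$ and
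$\xi$ such that, for every test function $f$ and uniformly in $t$,
\[
\mathbb E\big[(h^\eps_t(f)-\phi_t(f))^2\big]
=\varrho_\eps\,\mathbb E\big[\phi_0(\partial_1f)^2\big]+o(\varrho_\eps).
\]
In particular, the finite-dimensional distributions of $h^\eps$ and $\phi$ are at
$2$-Wasserstein distance $O(\eps\sqrt{\log(1/\eps)})$.
\end{theorem}

In this coupling, $\xi$ is built from the Brownian motions that drive the beads.
We do not claim that it is the best of all couplings. The optimality in
Theorem~\ref{thm:S} involves no coupling.

\begin{remark}
Here is a heuristic explanation, which is not used below. The formal
hydrodynamic equation is
$\partial_th=\frac12\partial_2^2h+\frac\pi2\partial_1[(\partial_2h)^2\tan(\pi\partial_1h)]$.
Only the horizontal flux is nonlinear, and this accounts for $\partial_1$ in both
theorems. The quadratic part of that flux has correlations of order
$(|x|^2+t)^{-2}$, whose space-time integral diverges logarithmically.
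\end{remark}

\subsection*{Organization of the paper}
Section~\ref{sec:spec} reduces both theorems to the asymptotics of a resolvent
norm, Proposition~\ref{prop:key}. Section~\ref{sec:static} concerns only $\bP$
and constructs the corrector. The upper bound in Proposition~\ref{prop:key} is
proved in Section~\ref{sec:upper}, and the lower bound in
Section~\ref{sec:lower}. Appendix~\ref{app} contains two computations with the
kernel $K$.

\section{Reduction to a resolvent estimate}\label{sec:spec}

\subsection{Dirichlet form and spectral measures}
For a bead $x\in\omega$, let $\partial_xG$ be the derivative of $G(\omega)$ in
the vertical position of $x$. For example, $\partial_xX(f)=-f(x)$. For fields
indexed by the beads we write
\[
v\cdot v'=\sum_{x\in\omega}v(x)v'(x),\qquad
|v|_\ell^2=\sum_{y\in\omega_\ell}|v(\ell,y)|^2,\qquad [v]_\ell^2=\E|v|_\ell^2 .
\]
The semigroup $P^B_t$ of the dynamics in $B$ has the closed form
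$\cE^B(G)=\frac12\E\sum_{x\in\omega\cap B}(\partial_xG)^2$. Its domain consists
of the $G\in L^2(\bP)$ that are in $H^1$ on almost every polytope and have finite
energy. These forms increase with $B$. By monotone convergence of forms
\cite{Sim78}, their supremum
\[
\cE(G)=\tfrac12\E[\partial G\cdot\partial G]
\]
is closed, and $P^B_t$ converges strongly to the semigroup $P_t=e^{-tH}$ of $\cE$
as $B\uparrow F_\infty$. This holds along every exhausting sequence of boxes,
since such a sequence has an increasing subsequence. By \ref{D2}, $P_t$ is the
semigroup of $\eta$.

Let $\lambda_0(p)=\frac12p\cdot Dp$ and
$\Lambda=-\frac12\sum_{ij}D_{ij}\nabla_i^-\nabla_j$. The symbol $\Lambda(p)$ is
real and even, and equals $\lambda_0(p)(1+O(|p|^2))$. The next lemma is proved in
Appendix~\ref{app}.

\begin{lemma}\label{lem:cov}
We have $|K(x)|\le C/(1+|x|)$. Moreover $\E X(f)^2=\int|\hat f|^2\dd\cc$, where
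\[
\cc(\dd p)=\frac{\dd p}{(2\pi)^3\lambda_1(p)}\quad\text{on }[-\pi,\pi]\times\R .
\]
For $|p_2|\le1$ we have $\lambda_1(p)\asymp|p|^2$ and
$\lambda_1(p)=\lambda_0(p)(1+O(|p|^2))$. For $|p_2|>1$ we have
$\int_{-\pi}^\pi\lambda_1(p)^{-1}\dd p_1\le C/p_2^2$.
\end{lemma}

Since $H$ commutes with translations, there are probability measures
$\nu_p=\nu_{-p}$ on $[0,\infty)$ with
\[
\langle X(f),F(H)X(g)\rangle
=\int\hat f\,\overline{\hat g}\int F(\lambda)\,\nu_p(\dd\lambda)\,\cc(\dd p)
\]
for bounded $F$. The identity $\cE(X(f))=\|f\|^2/(2\pi)$ shows that $\nu_p$ has
mean $\lambda_1(p)$. We measure its spread by
\[
\delta(p)=\int\frac{(\lambda-\lambda_1)^2}{\lambda_1(\lambda+\lambda_1)}\nu_p(\dd\lambda)\le2,
\qquad
d(N)=N^2\int_{\frac1{2N}\le|p|\le\frac1N}\delta(p)\,\dd p\quad(N\ge1).
\]
Apply \ref{D3} with $i=j=2$, and use $\int(\lambda-\lambda_1)\dd\nu_p=0$. This
gives, for almost every $p$,
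\begin{equation}\label{eq:uhat}
2\pi\lambda_1\hat u_T=\int(1-e^{-T\lambda})\dd\nu_p
=1-e^{-T\lambda_1}-\int\Psi(T\lambda,T\lambda_1)
\frac{(\lambda-\lambda_1)^2}{\lambda_1(\lambda+\lambda_1)}\dd\nu_p ,
\end{equation}
where
\[
\Psi(u,v)=\frac{v(u+v)}{(u-v)^2}\big(e^{-u}-e^{-v}+(u-v)e^{-v}\big).
\]
The function $\Psi$ extends continuously to $[0,\infty]\times(0,\infty)$, and
\begin{equation}\label{eq:Psi}
\Psi(\infty,v)=ve^{-v},\qquad 0\le\Psi(u,v)\le C\min(1,v).
\end{equation}
For the last bound, if $v\le1$ the bracket is at most $\min(|u-v|,|u-v|^2)$. If
$v\ge1$, it is at most $1$, $(u-v)^2e^{-v/2}$ and $ue^{-v}$ on $[0,v/2]$,
$[v/2,2v]$ and $[2v,\infty)$ respectively.

\subsection{The resolvent norm of the nonlinear drift}
Let $\cT$ be the space of real odd functions on $\R^2$ that are finite sums of
terms $b(x_1)x_2^je^{-x_2^2}$ with $b\in C_c^\infty(\R)$. It is dense in the real
odd Schwartz functions. For $f\in\cT$ let $f_N=f(\cdot/N)$, restricted to
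$F_\infty$. Both $f_N$ and $\Lambda f_N$ are odd, so they have integral zero.
Define
\[
V_N(G)=\cE(X(f_N),G)-\langle X(\Lambda f_N),G\rangle,\qquad
c_f=\frac{\|\partial_1f\|^2}{8\pi\sigma^2}.
\]
By the spectral theorem, for $\mu>0$,
\begin{equation}\label{eq:var}
\mathcal R_N(\mu):=\sup_G\frac{V_N(G)^2}{\cE(G)+\mu N^{-2}\|G\|_2^2}
=\int|\hat f_N|^2\int\frac{(\lambda-\Lambda(p))^2}{\lambda+\mu N^{-2}}
\,\nu_p(\dd\lambda)\,\cc(\dd p).
\end{equation}

\begin{proposition}\label{prop:key}
\begin{enumerate}[label=\textup{(\roman*)}]
\item $d(N)\le CN^{-2}\log(2N)$ for all $N\ge1$.
\item For every $f\in\cT$ and $\mu>0$, $\mathcal R_N(\mu)/\log N\to c_f$ as
$N\to\infty$.
\end{enumerate}
\end{proposition}

Sections \ref{sec:static}--\ref{sec:lower} prove this proposition. We first
deduce the main results. Put $N=1/\eps$, and let $\fm_N(\dd p,\dd u)$ be the
image under $(p,\lambda)\mapsto(Np,N^2\lambda)$ of the measure
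\[
\frac{N^4}{\log N}\,\ic_{|p|\le1}
\frac{(\lambda-\lambda_1)^2}{\lambda_1(\lambda+\lambda_1)}\,\nu_p(\dd\lambda)\,\dd p .
\]

\begin{lemma}\label{lem:m}
For $N\ge2$ and $R>0$, $\fm_N(R/2\le|p|\le R)\le CR^4(1+|\log R|)$. On
$\R^2\times[0,\infty]$, the measures $\fm_N$ converge vaguely to
$\frac{p_1^2}{4\sigma^2}\dd p\otimes\delta_\infty$.
\end{lemma}

\begin{proof}
The bound follows from Proposition~\ref{prop:key}(i). Let $\fm$ be a limit point.
It is even in $p$ and does not charge $\{p=0\}$. By Poisson summation,
$\hat f_N(p)=N^2\hat f(Np)$ up to a rapidly decaying error. By
Lemma~\ref{lem:cov}, discarding $|p|>1$ and replacing $\Lambda$ by $\lambda_1$ in
\eqref{eq:var} changes $\mathcal R_N(\mu)^{1/2}$ by $O(1)$. So (ii) gives
\[
\int|\hat f(p)|^2\,\frac{u+\lambda_0(p)}{u+\mu}\,\fm(\dd p,\dd u)
=\frac1{4\sigma^2}\int p_1^2|\hat f(p)|^2\dd p\qquad(f\in\cT,\ \mu>0).
\]
The fraction is strictly decreasing in $\mu$ unless $u=\infty$. Hence $\fm$ is
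carried by $\{u=\infty\}$. The identity extends to all real odd Schwartz $f$, and
then determines the even measure $\fm$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:S}]
Let $T=tN^2$. By \ref{D3}, $\hat S_T=-2\pi\Lambda\hat u_T$, and
\[
S_T[\varphi(\eps\,\cdot)]=(2\pi)^{-2}\int_{\R^2}\hat\varphi(p)\hat S_T(\eps p)\,\dd p .
\]
By \eqref{eq:uhat}, $|\hat S_T|\le|\Lambda|\min(T,1/\lambda_1)$. With
Lemma~\ref{lem:cov}, the region $|p|>N$ therefore contributes
$O(\eps^2\min(1,t))$. On $|p|\le N$, the term $1-e^{-T\lambda_1}$ in
\eqref{eq:uhat} contributes to $\hat S_T(\eps p)$ the amount
\[
e^{-t\lambda_0(p)}-1+O\big(\eps^2|p|^2\min(1,t|p|^2)\big).
\]
Up to $O(\eps^2\min(1,t))$, the difference in \eqref{eq:unif} thus equals
\[
\frac{\eps^2\log(1/\eps)}{(2\pi)^2}\int\hat\varphi(p)\,
\frac{\Lambda(\eps p)}{\lambda_1(\eps p)}\,
\Psi\big(tu,T\lambda_1(\eps p)\big)\,\fm_N(\dd p,\dd u).
\]
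Both claims follow from \eqref{eq:Psi} and Lemma~\ref{lem:m}, because
$t\cA e^{t\cA}\partial_1^2$ has symbol $p_1^2\,t\lambda_0e^{-t\lambda_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SHE}]
Equation \eqref{eq:SHE} is scale invariant, so we work in microscopic variables.
Extend the process and its noise increments to negative times by stationarity.
The coupling will be stationary, so it suffices to take $t=0$. Let
$g=\eps^2f(\eps\,\cdot)$ and $g_s=e^{s\cA}g$. Denote by $W(x)$ the Brownian motion
of the bead $x$, and set
\[
\dd M_s(g)=-\sum_{x\in\eta_s}g(x)\,\dd W_s(x),\qquad
X^{\rm lin}=\int_{-\infty}^0\dd M_s(g_{-s}).
\]
In a box containing the support of a mean-zero function $g'$, $M(g')$ is the
martingale part of $X(g')$. Computing its bracket with the martingale
$P_{-s}F(\eta_s)$ gives, for $s<s'\le0$,
\[
\mathbb E\big[F(\eta_0)(M_{s'}(g')-M_s(g'))\big]
=2\langle F,(P_{-s'}-P_{-s})X(g')\rangle .
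\]
By \ref{D2} and It\^o's isometry, this identity passes to infinite volume. It
then extends by density to $F\in L^2$ and Schwartz $g'$. Hence
\[
\mathbb E[X(g)X^{\rm lin}]=\int|\hat g|^2\int\frac{2\lambda}{\lambda+\lambda_0}\dd\nu_p\,\dd\cc,
\qquad
\mathbb E[(X^{\rm lin})^2]=\int|\hat g|^2\int\frac{\lambda}{\lambda_0}\dd\nu_p\,\dd\cc .
\]
Expanding the square and using Lemmas \ref{lem:cov} and \ref{lem:m}, we get
\[
\mathbb E(X(g)-X^{\rm lin})^2
=\int|\hat g|^2\int\frac{(\lambda-\lambda_0)^2}{\lambda_0(\lambda+\lambda_0)}\dd\nu_p\,\dd\cc
=\varrho_\eps\int\frac{p_1^2|\hat f|^2\,\dd p}{(2\pi)^3\lambda_0}+o(\varrho_\eps).
\]
The last integral is $\mathbb E\phi_0(\partial_1f)^2$.

It remains to replace $M$ by a white noise. Let $\mathcal B\subset L^2(\R^2)$ be
the space of real functions with spectrum in the disc of radius
$b=\eps\log^{1/4}(1/\eps)$, and let $\Pi$ be the corresponding Fourier
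projection. Restriction to $F_\infty$ is isometric on $\mathcal B$. The sampling
operator $A_\omega g=(\sqrt\pi g(x))_{x\in\omega}$ from $\mathcal B$ to
$\ell^2(\omega)$ is closed and densely defined. It is almost surely injective for
small $\eps$: by Jensen's formula, the zeros of a nonzero entire function of type
$b$ have density $O(b)$. So $A_\omega=U_\omega\Gamma^{1/2}$, where $U_\omega$ is an
isometry and $\Gamma=A_\omega^*A_\omega$. For Schwartz $g\in\mathcal B$ we have
$(\Gamma-1)g=\pi\Pi(g\tilde\omega)$. The spectral density of $\tilde\omega$ is
bounded near $0$, so
\[
\E\|A_\omega g-U_\omega g\|_{\ell^2}^2=\E\|(\Gamma^{1/2}-1)g\|^2
\le\E\|(\Gamma-1)g\|^2\le Cb^2\|g\|^2 .
\]
Put $\xi(\dd s,g)=-U_{\eta_s}g\cdot\dd W_s$ for $g\in\mathcal B$, and use an
independent white noise on $\mathcal B^\perp$. By L\'evy's theorem, $\xi$ is a
space-time white noise. For small $\eps$ all the $g_s$ lie in $\mathcal B$, and
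\[
\mathbb E(X^{\rm lin}-\phi_0(g))^2\le Cb^2\int_0^\infty\|g_s\|^2\dd s=o(\varrho_\eps).\qedhere
\]
\end{proof}

\section{Equilibrium estimates}\label{sec:static}

\subsection{The lines as a Markov chain}
Let $\cF_\ell$ and $\cG_\ell$ be the $\sigma$-algebras generated by the lines of
index $\le\ell$ and $\ge\ell$ respectively. Set
\[
r_\zeta(y)=\frac1{y-\zeta},\qquad\kappa=\frac\gamma\sigma+i ,
\]
so that $|\kappa|^2=\sigma^{-2}=D_{11}$ and $\Re\kappa=D_{12}$. Sums over a line
are symmetric principal values. We use the following result, which is
\cite[Sections 6 and 8]{NV} for $\beta=2$, rescaled to density $1/\pi$. The
identification with $\bP_\gamma$ made there relies on \cite{ANvM}.

\begin{theorem}[Najnudel--Vir\'ag]\label{thm:NV}
Under $\bP$, the lines form a Markov chain. Given $\cF_\ell$, attach independent
mean-one exponential weights $w(y)$ to the beads $y\in\omega_\ell$. Then
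$\omega_{\ell+1}$ is the zero set of\footnote{By \eqref{eq:arg}, the constant
$\gamma/\sigma$ makes the mean distance from a bead to the next one above it on
the following line equal to $\arg\kappa=\arccos\gamma$, as in \cite{Bou,NV}. This
gives $\E\nabla_1h=\frac1\pi\arcsin\gamma$. The value printed in \cite{CGT} has
the opposite sign; we do not use it.}
\[
\sS_\ell(\zeta)=\frac\gamma\sigma+\sum_{y\in\omega_\ell}w(y)r_\zeta(y).
\]
\end{theorem}

For $\Im\zeta>0$ define
\[
m_\ell=\sum_{y\in\omega_\ell}r_\zeta(y)-i,\qquad
e_\ell=\frac{\sS_\ell}\kappa-1,\qquad \sL_\ell=\log(1+e_\ell).
\]
Then $\kappa e_\ell-m_\ell=\sum(w-1)r_\zeta$. We often drop $\ell$, and a prime
on these functions means $\partial_\zeta$.

For real $b\in C_c^\infty(\R)$ the sine process satisfies
\begin{equation}\label{eq:subg}
\E e^{\tilde\omega_\ell(b)}\le\exp\big(C\|b\|_{\dot H^{1/2}}^2\big).
\end{equation}
Indeed, for the eigenangles of a Haar unitary matrix the left side is a
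normalised Toeplitz determinant, which increases to its strong Szeg\H o limit
\cite{Sim05}. Fatou's lemma gives \eqref{eq:subg}. Now let $R=\Im\zeta\ge1$. We
have $\|r_\zeta\|_{\dot H^{1/2}}=C/R$ and $\sum|r_\zeta|^2=(1+\Im m)/R$. So
\eqref{eq:subg} and Rosenthal's inequality give
\begin{equation}\label{eq:mom}
m=O_*(R^{-1}),\qquad e=O_*(R^{-1/2}).
\end{equation}
By Cauchy's formula, such bounds also hold for the supremum over a disc of
radius $R/2$, and each derivative gains a factor $1/R$. As they hold for suprema
over unit intervals, they hold under $\E^0$ too.

The function $\sS_\ell$ maps the upper half-plane to itself. On $\R$ it is
negative exactly where $\nabla_1h(\ell,\cdot)=-\frac12$, and $\sS_\ell(iR)\to\kappa$
in probability. Therefore
\begin{equation}\label{eq:arg}
\Im\sL_\ell(y+i0)=-\pi\nabla_1\tilde h(\ell,y),\qquad \sL_\ell'=m_\ell-m_{\ell+1}.
\end{equation}
In the second identity, both sides have the same imaginary part and vanish at
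$i\infty$. In particular, $\sS_\ell$ and the weights on line $\ell$ are functions
of $(\omega_\ell,\omega_{\ell+1})$.

Apply Theorem~\ref{thm:NV} to the reflected configuration. We get weights
$\tilde w(y')$, $y'\in\omega_{\ell+1}$, which given $\cG_{\ell+1}$ are independent
mean-one exponentials, such that
$\tilde\sS=-\gamma/\sigma+\sum\tilde w(y')r_\zeta(y')$ has zero set $\omega_\ell$.
The functions $\tilde\sS$ and $-1/\sS$ have the same argument on $\R$, and
$\tilde\sS(iR)\to-\bar\kappa$. Hence $\sS\tilde\sS=-\sigma^{-2}$. Comparing residues
gives $\sigma^2\tilde w(y')\sS'(y')=1=\sigma^2w(y)\tilde\sS'(y)$. This says that
\[
Q_\ell(y',y)=\frac{\sigma^2\tilde w(y')w(y)}{(y'-y)^2},
\qquad y'\in\omega_{\ell+1},\ y\in\omega_\ell,
\]
is doubly stochastic, so it contracts every $\ell^q$ norm. Partial fractions and
$\sS(y')=0$ give
\begin{align}
\sum_yQ(y',y)(y'-y)r_\zeta(y)&=\sigma^2\tilde w(y')\sS(\zeta)r_\zeta(y'),\label{eq:id1}\\
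Qr_\zeta=r_\zeta+\sigma^2\tilde w\,\sS(\zeta)r_\zeta^2,&\qquad
Q^{\mathsf T}r_\zeta=r_\zeta-w\,r_\zeta^2/\sS(\zeta).\label{eq:id2}
\end{align}
The first identity in \eqref{eq:id2} is \eqref{eq:id1} multiplied by
$r_\zeta(y')$. The second is its mirror image.

\begin{lemma}\label{lem:cond}
Let $R=\Im\zeta\ge1$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The variables $\sL-e+e^2/2$, $em$ and $e'$ are $O_*(R^{-3/2})$, and
$\sL-e=O_*(R^{-1})$. The conditional means of all four given $\cF_\ell$ are
$O_*(R^{-2})$.
\item For $F\in\{e,e^2,Re'\}$ we have
$\sup_{y'}|\E[\tilde w(y')F\mid\cG_{\ell+1}]|=O_*(R^{-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde e=-\tilde\sS/\bar\kappa-1$. Then $\tilde e=O_*(R^{-1/2})$ and
$(1+e)(1+\tilde e)=1$. So $1/\sS=O_*(1)$, and
$\sL=e-e^2/2+e^3/3+O_*(R^{-2})$. Given $\cF_\ell$, the first three moments of
$\kappa e-m$ are $0$, $m'$ and $m''$. Together with \eqref{eq:mom}, this proves
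(a). For (b), write $e=-\tilde e-e\tilde e$ and note that
\[
\E[\tilde w(y')\tilde e\mid\cG_{\ell+1}]=-(m_{\ell+1}+r_\zeta(y'))/\bar\kappa .
\]
The terms $e\tilde e$ and $e^2$ are $O_*(R^{-1})$, and are handled by conditional
Cauchy--Schwarz. The same argument applies after differentiating in $\zeta$.
\end{proof}

\subsection{A random walk across the lines}
For a bead $x$ on line $\ell$ and $n\ge0$, define probability vectors on the lines
$\ell\pm n$ by
\[
\pp_n^x=Q_{\ell+n-1}\cdots Q_\ell\,\ic_x,\qquad
\pp_{-n}^x=Q_{\ell-n}^{\mathsf T}\cdots Q_{\ell-1}^{\mathsf T}\ic_x .
\]
They are mirror images of each other. Under $\E^0$, write $\pp_n=\pp_n^0$ and
$q_n=\E^0|\pp_n|_n^2$. Let $\bar\pp_n(y)=\Im r_{n/\bar\kappa}(y)$. This is $\pi$
times the Cauchy density with centre $n\gamma\sigma$ and scale $n\sigma^2$.

\begin{proposition}\label{prop:walk}
As $n\to\infty$, we have $nq_n\to1/(2\sigma^2)$ and
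$n\,\E^0|\pp_n-\bar\pp_n|_n^2\to0$.
\end{proposition}

\begin{proof}
\emph{Weak convergence.} Fix $z$ with $\Im z>0$, and let
$\zeta_j=nz-(n-j)/\kappa$ for $0\le j\le n$. Then $\Im\zeta_j\ge n\Im z$. By
\eqref{eq:id2} and \eqref{eq:mom},
\[
\pp_{j+1}(r_{\zeta_{j+1}})-\pp_j(r_{\zeta_j})
=-\kappa^{-1}\pp_j\big((w-1)r_{\zeta_{j+1}}^2\big)+O_*(n^{-5/2}).
\]
The first terms on the right are martingale differences of size $O_*(n^{-2})$.
Summing over $j$,
\begin{equation}\label{eq:cauchy}
n\,\pp_n(r_{nz})\longrightarrow(1/\kappa-z)^{-1}\quad\text{in }L^2 .
\end{equation}
So $\pp_n$, rescaled by $n$, converges weakly in probability to a Cauchy law of
scale $\sigma^2$.

\emph{Dissipation.} Fix $a\in(0,\frac12)$. Partition $\R$ into intervals $J$ of
length $r=an$, with an independent uniform shift. Let $\#J$ and $w(J)$ be the
number and the total weight of the beads of line $n$ in $J$. Let $\tilde w(J)$ be
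the total weight $\tilde w$ on line $n+1$ in $J$. Call $J$ good if all three
numbers lie in $[(1-a)r/\pi,2r/\pi]$. The counts of the sine process are sums of
independent Bernoulli variables, so $J$ is bad with probability smaller than any
power of $r$. Double stochasticity and stationarity give
\begin{equation}\label{eq:bad}
\E^0\sum_{J\text{ bad}}\pp_n(J)(1+w(J))^2
=\frac\pi r\,\E\big[\#J\,(1+w(J))^2;\,J\text{ bad}\big]=O(r^{-3}).
\end{equation}
The quantity $|\pp_n|_n^2-|\pp_{n+1}|_{n+1}^2$ is the sum over $y'$ of the variance
of $\pp_n$ under $Q_n(y',\cdot)$. For $y,y'\in J$ we have
$Q_n(y',y)\ge\sigma^2\tilde w(y')w(y)/r^2$. So this quantity is at least
\[
\sum_{J\text{ good}}\frac{\sigma^2\tilde w(J)}{2r^2w(J)}
\sum_{y,z\in\omega_n\cap J}w(y)w(z)(\pp_n(y)-\pp_n(z))^2 .
\]
The prefactor is at least $c/r^2$. By \eqref{eq:bad} we may then add the bad
intervals and average over $w$, which is independent of $\cF_n$. We obtain
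\[
\E^0\sum_J\sum_{y,z\in\omega_n\cap J}(\pp_n(y)-\pp_n(z))^2
\le Cr^2(q_n-q_{n+1})+O(r^{-3}).
\]
On good intervals use
$\#J\sum_y\pp_n(y)^2=\pp_n(J)^2+\frac12\sum_{y,z}(\pp_n(y)-\pp_n(z))^2$, and on bad
ones use \eqref{eq:bad}. By weak convergence and Cauchy--Schwarz,
$\limsup\E^0\sum_J\pp_n(J)^2\le a/(2\pi\sigma^2)$. Altogether, with $C$ independent
of $a$,
\[
q_n\le Can(q_n-q_{n+1})+\frac{c_a+o(1)}n,\qquad c_a=\frac1{2\sigma^2(1-a)} .
\]
Thus $x_n=nq_n$ satisfies
$x_{n+1}\le(1+\frac1n)\big(x_n-\frac{x_n-c_a-o(1)}{Can}\big)$. If $Ca<1$, this
implies $\limsup x_n\le c_a/(1-Ca)$. Letting $a\to0$ gives
$\limsup nq_n\le1/(2\sigma^2)$.

\emph{Conclusion.} Taking $z=1/\bar\kappa$ in \eqref{eq:cauchy} gives
$n\E^0\pp_n(\bar\pp_n)\to1/(2\sigma^2)$. The bound on $K$ shows that line $n$ has
intensity $1/\pi+O(n^{-2})$ under $\E^0$, so
$n\E^0|\bar\pp_n|_n^2\to1/(2\sigma^2)$ as well. Hence
\[
0\le n\E^0|\pp_n-\bar\pp_n|_n^2=nq_n-1/(2\sigma^2)+o(1),
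\]
and both claims follow.
\end{proof}

\subsection{The corrector}
Call $G$ \emph{regular} if it depends only on $\nabla h$ in a bounded set, is
locally Lipschitz in the bead positions, and both $G$ and $\sum_x|\partial_xG|$
are in $L^2$. Fix $f\in\cT$, and choose $M$ such that $f$ vanishes for
$|x_1|\ge M-1$. Define
\[
\chi^\to(x)=\sum_{n\ge0}\pp^x_n\big((w-1)\nabla_1f_N\big),\qquad
\chi^\gets(x)=\sum_{n\ge0}\pp^x_{-n}\big((\tilde w-1)\nabla_1^-f_N\big).
\]

\begin{proposition}\label{prop:corr}
There are a field $\chi$ with $\sup_\ell|\chi|_\ell\in L^2$ and a variable $Z$
with $\|Z\|_2\le C/N$ such that, for every regular $G$,
\begin{equation}\label{eq:ibp}
V_N(G)=\tfrac12\E[\chi\cdot\partial G]+\E[ZG].
\end{equation}
Moreover,
\begin{gather}
\sup_\ell\big[\chi-\tfrac12(\chi^\gets-\chi^\to)\big]_\ell^2\le C/N,\label{eq:rem}\\
\sum_{|\ell|\le2MN}[\chi]_\ell^2=(2c_f+o(1))\log N,\qquad
\sup_{|\ell|>2MN}[\chi]_\ell^2\le C/N.\label{eq:size}
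\end{gather}
\end{proposition}

\begin{proof}
Write $f_\ell=f_N(\ell,\cdot)$, which is an entire function, and set
\[
\beta_\ell=f_\ell'+\bar\kappa\nabla_1f_\ell,\qquad
\cI[F]=\frac1\pi\Im\int_{\R+iN}F(\zeta)\,\dd\zeta .
\]
On $\R+iN$, the functions $\beta_\ell$, $f_\ell'$, $f_\ell/N$ and
$N\nabla_1\nabla_1^-f_\ell$ have bounded $L^1$ norms. They vanish for $|\ell|>MN$.
Cauchy's formula reads $f_\ell(y)=\cI[f_\ell\,r_\cdot(y)]$.

\emph{Step 1: integration by parts.} Label the later lines by interlacing from
line $\ell$. Vary one weight $w=w(y)$ on line $\ell$, keeping $\cF_\ell$ and all
other labelled weights fixed. Differentiating $\sS(y')=0$ gives
$w\partial_wy'=Q_\ell(y',y)(y'-y)$. To control these displacements, fix
$\zeta\in\R+iN$ and note that
\[
a(y'):=\sum_yQ_\ell(y',y)|y'-y||r_\zeta(y)|
\le\sup_{|y-y'|\le1}|r_\zeta(y)|
+\tilde w(y')\sum_{|y-y'|>1}\frac{w(y)|r_\zeta(y)|}{|y-y'|}.
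\]
The maximum of the right side over $y'\in[n,n+1]$ has $L^4$ norm
$O(\log|n|/|n|)$. So $\sup a\in L^4$. By Fubini, line $\ell+1$ is then a locally
absolutely continuous function of $w$ in the supremum norm.

At fixed weights, the map from one line to the next is increasing and commutes
with shifts. It is therefore $1$-Lipschitz in the supremum norm, and implicit
differentiation shows that its derivative is $Q$. Hence $G$ is locally absolutely
continuous in $w$. The bead positions have locally absolutely continuous laws, so
Rademacher's theorem gives, almost surely,
\[
w\partial_wG=\sum_{y'}\psi_{\ell+1}(y')Q_\ell(y',y)(y'-y),\qquad
\psi_{\ell+1}(y')=\sum_{n\ge0}\pp_n^{(\ell+1,y')}(\partial G).
\]
Here $\sum|\psi_{\ell+1}|\le\sum|\partial_xG|$. Now apply the identity
$\E[w\partial_wF]=\E[(w-1)F]$ to $F=(1-e_\ell/2)G$, multiply by $r_\zeta(y)$ and
sum over $y$. The bound on $\sup a$ justifies the summation. By \eqref{eq:id1} and
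$\sigma^2\sS=(1+e)/\bar\kappa$,
\begin{equation}\label{eq:one}
\E\Big[\frac{(1+e)(1-e/2)}{\bar\kappa}\sum_{y'}\psi_{\ell+1}\tilde w\,r_\zeta\Big]
=\E[G\,\mathsf d_\ell],\qquad
\mathsf d_\ell=\Big(1-\frac e2\Big)(\kappa e-m)+\frac{e'}2 .
\end{equation}
Define a field $\Xi$ that vanishes for $\ell<-MN$ and satisfies
\[
\Xi_{\ell+1}=Q_\ell\Xi_\ell
+\tilde w\,\cI\big[\bar\kappa^{-1}\beta_\ell(1+e_\ell)(1-e_\ell/2)\,r_\cdot\big].
\]
There are finitely many source terms, so $\sup_\ell|\Xi|_\ell\in L^2$. Multiply
\eqref{eq:one} by $\beta_\ell$, apply $\cI$ and sum over $\ell$. This yields
\begin{equation}\label{eq:Xi}
\E[\Xi\cdot\partial G]=\E\Big[G\sum_\ell\cI[\beta_\ell\mathsf d_\ell]\Big].
\end{equation}

\emph{Step 2: the divergence is almost linear.} By Lemma~\ref{lem:cond}(a), the
variable $\mathsf d_\ell-(\kappa\sL_\ell-m_\ell)$ is $O_*(N^{-3/2})$, and its mean
given $\cF_\ell$ is $O_*(N^{-2})$. It is also $\cF_{\ell+1}$-measurable. Its total
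contribution to the sum in \eqref{eq:Xi} is therefore $O(1/N)$ in $L^2$.
Integrating and summing by parts with \eqref{eq:arg}, we find
\[
\sum_\ell\cI[\beta_\ell(\kappa\sL_\ell-m_\ell)]
=\sum_\ell\cI\big[D_{11}\nabla_1f_\ell\,\sL_\ell
-(f_\ell'+\bar\kappa\nabla_1f_\ell+\kappa\nabla_1^-f_\ell)\,m_\ell\big].
\]
We have
$\bar\kappa\nabla_1+\kappa\nabla_1^-=D_{12}(\nabla_1+\nabla_1^-)-i\nabla_1\nabla_1^-$.
The last term contributes $O_*(1/N)$ by \eqref{eq:mom}. The other coefficients are
real on $\R$. Move the contour to $\R$, where $\Im m=\pi\tilde\omega$ and
$\Im\sL=-\pi\nabla_1\tilde h$. The remaining terms become
\[
-D_{11}\int\nabla_1f_N\,\nabla_1\tilde h
-\int\big(\nabla_2f_N+D_{12}(\nabla_1+\nabla_1^-)f_N\big)\nabla_2\tilde h
=-2X(\Lambda f_N).
\]
Since $\cE(X(f_N),G)=-\frac12\E[f_N\cdot\partial G]$, identity \eqref{eq:ibp} holds
with the field $\chi^+=\Xi-f_N$.

\emph{Step 3: the field is close to $f_N$.} By \eqref{eq:id2} and
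$\partial_\zeta r_\zeta=r_\zeta^2$,
\[
Q_\ell f_\ell=f_\ell-\tilde w\,\cI\big[\bar\kappa^{-1}(f_\ell(1+e_\ell))'\,r_\cdot\big].
\]
Subtracting $f_N$ from the recursion for $\Xi$ gives the exact formula
\[
\chi^+_{\ell+1}=Q_\ell\chi^+_\ell+(\tilde w-1)\nabla_1f_\ell+v_{\ell+1},\qquad
v_{\ell+1}=\tilde w\,\cI\Big[\bar\kappa^{-1}
\big(\tfrac12\beta_\ell(e_\ell-e_\ell^2)-(f_\ell e_\ell)'\big)r_\cdot\Big].
\]
The terms $(\tilde w-1)\nabla_1f_\ell$ add up to $\chi^\gets$. Let
$\bar v_\ell=\E[v_\ell\mid\cG_\ell]$. Both $|r_\zeta|_\ell$ and
$|\tilde wr_\zeta|_\ell$ are $O_*(N^{-1/2})$. So \eqref{eq:mom} and
Lemma~\ref{lem:cond}(b) give
\[
[v]_\ell\le CN^{-1},\qquad[\bar v]_\ell\le CN^{-3/2}.
\]
For $j\le\ell$, the vectors $Q_{\ell-1}\cdots Q_j(v_j-\bar v_j)$ are reverse
martingale differences. Only $O(N)$ indices $j$ occur, and hence
$[\chi^+-\chi^\gets]_\ell\le C\sqrt N\,N^{-1}+CN\,N^{-3/2}\le CN^{-1/2}$.

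\emph{Step 4: symmetrisation.} The reflection $x\mapsto-x$ changes the signs of
$\tilde h$ and $\partial_x$, exchanges $w$ and $\tilde w$, and turns $\nabla_1^-$
into $-\nabla_1$. So \eqref{eq:ibp} also holds with a field $\chi^-$ satisfying
$[\chi^-+\chi^\to]_\ell\le CN^{-1/2}$. Take $\chi=\frac12(\chi^++\chi^-)$, which
gives \eqref{eq:rem}. On line $\ell$, the field $\chi^\gets$ is
$\cF_\ell$-measurable and $\E[\chi^\to\mid\cF_\ell]=0$, so the two are orthogonal.
The weights have variance one, and therefore
\[
[\chi^\to]_\ell^2=\frac1\pi\sum_{n\ge0}q_n\int|\nabla_1f_N(\ell+n,y)|^2\dd y .
\]
The mirror formula holds for $\chi^\gets$. Now \eqref{eq:size} follows from
Proposition~\ref{prop:walk} and $\|\nabla_1f_N\|\to\|\partial_1f\|$.
\end{proof}

By continuity, \eqref{eq:ibp} also holds for limits of regular functions in the
norm $\|G\|_2+\|\sum_x|\partial_xG|\|_2$. One example is $X(f_N)$.

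\section{The upper bound}\label{sec:upper}

The bounds \eqref{eq:size} are not summable over all lines, so Cauchy--Schwarz
cannot be applied directly in \eqref{eq:ibp}. We will show that a near-optimiser
in \eqref{eq:var} depends only weakly on distant lines.

\subsection{From finite to infinite volume}
Let $\sk_T=2\pi u_T/T$. It is even, and has integral one by \ref{D3}.

\begin{lemma}\label{lem:loc}
The function $\sk_T$ is nonnegative. Let $g$ be an odd Schwartz function on
$F_\infty$, let $|\vartheta|\le1$, and put
$G=T^{-1}\int_0^T\vartheta(t)P_tX(g)\,\dd t$. Then \eqref{eq:ibp} holds for $G$,
and for every Borel set $A\subset F_\infty$,
\begin{equation}\label{eq:loc}
\E\sum_{x\in\omega\cap A}(\partial_xG)^2\le\frac1\pi\int_A\sk_T*g^2 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{The linearised dynamics.} Fix a box $B$ and the set of active beads. By
\ref{D1} and shift covariance, the positions $Y_t$ of the active beads are
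nondecreasing and $1$-Lipschitz in the supremum norm, as functions of all the
initial positions. For fixed frozen beads, the evolution also contracts the
$\ell^1$ norm. Indeed, let $Y,Y'$ be two solutions with the same noise, and let
$\Phi$ be smooth, even and convex. Each reflection term contributes nonpositively
to $\dd\sum_x\Phi(Y_t(x)-Y'_t(x))$, because the constraint that is tight for one
solution is satisfied by the other. Then let $\Phi\to|\cdot|$.

So the derivatives $\partial_xY_t(x')$ exist almost everywhere and are
nonnegative. Their sum over $x$ is at most $1$. For active $x$, so is their sum
over $x'$. For continuous, bounded and integrable $b$, define
\[
X^B(b)=-\sum_{(\ell,y)\in\omega\cap B}\int_0^yb(\ell,z)\dd z,\qquad
\sD_t^Bb(x)=-\partial_xP_t^BX^B(b).
\]
Thus $\sD_t^Bb(x)$ is the average over the noise of
$\sum_{x'}\partial_xY_t(x')\,b(Y_t(x'))$. It follows that
\begin{equation}\label{eq:pos}
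|\sD_t^Bb|\le\sD_t^B|b|,\qquad
\sum_x\sD_t^B|b|(x)\le P_t^B\omega(|b|),\qquad
(\sD_t^Bb)^2\le\sD_t^B(b^2)\ \text{ on }\omega\cap B.
\end{equation}
Put $\sD^B=T^{-1}\int_0^T\sD_t^B\dd t$. For bounded, compactly supported $\varphi$,
as $B\uparrow F_\infty$,
\begin{equation}\label{eq:lim}
\E[\varphi\cdot\sD^Bb]=\frac2T\langle X^B(\varphi),(1-P^B_T)X^B(b)\rangle
\longrightarrow\frac1\pi\int\varphi\;\sk_T*b .
\end{equation}
To see this, suppose first that $\varphi$ and $b$ have compact support and mean
zero. Then $X^B-X$ is constant on polytopes, and the claim follows from
$P_T^B\to P_T$ and \eqref{eq:uhat}. Such functions are dense in $L^2(F_\infty)$, and
the bilinear forms are bounded by $\|\varphi\|\|b\|/\pi$. This proves
\eqref{eq:lim}, and hence $\sk_T\ge0$.

Let $B=\{-L,\dots,L\}\times[-s,s]$ with $s\ge L$. Multiply $g$ by an even cutoff
supported in $F_L$ and increasing to $1$, to get $g_L$. Put
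$G^B=T^{-1}\int_0^T\vartheta P_t^BX(g_L)\dd t$. Then $G^B\to G$ in $L^2$ as
$L\to\infty$, uniformly in $s$. Also $|\partial G^B|\le\sD^B|g|$, and
$(\partial G^B)^2\le\sD^B(g^2)$ on $B$. Lower semicontinuity and \eqref{eq:lim}
give \eqref{eq:loc}.

\emph{Validity of \eqref{eq:ibp}.} The function $G^B$ may jump when a bead crosses
the height $\pm s$. We remove the jumps by averaging:
\[
G_L=L^{-5}\int_{L^5}^{2L^5}(-L)\vee G^B\wedge L\;\dd s .
\]
Moving one bead by $z$ changes the active set only for values of $s$ in a set of
measure at most $|z|$. So $G_L$ is regular, and $\partial G_L=\alpha_L+\alpha_L'$
with
\[
|\alpha_L|\le L^{-5}\int_{L^5}^{2L^5}\sD^B|g|\,\dd s,\qquad
|\alpha_L'(\ell,y)|\le2L^{-4}\,\ic_{|\ell|\le L,\,|y|\le2L^5}.
\]
We have $\E[\alpha'_L\cdot\alpha'_L]\le CL^{-2}$ and
$\sum_{|\ell|\le L}[\chi]_\ell^2=O(L)$, so $\E[\chi\cdot\alpha_L']\to0$. By
\eqref{eq:pos}, $\sum|\alpha_L|$ is bounded in $L^2$. Since $G_L\to G$ in $L^2$
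and $\cE$ is closed, $\alpha_L$ converges weakly to $\partial G$. In particular
$V_N(G_L)\to V_N(G)$ and $\sum|\partial_xG|\in L^2$. Finally, \eqref{eq:pos} and
\eqref{eq:lim} give
\[
\limsup_{L\to\infty}\E\sum_{x\notin F_R}|\alpha_L(x)|
\le\frac1\pi\Big(\int|g|-\int_{F_R}\sk_T*|g|\Big).
\]
This tends to $0$ as $R\to\infty$, because $\int\sk_T=1$. As $\sup|\chi|\in L^2$,
we conclude that $\E[\chi\cdot\alpha_L]\to\E[\chi\cdot\partial G]$. So
\eqref{eq:ibp} passes from $G_L$ to $G$.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $\tau_T(R)=\int_{|x|\ge R}\sk_T$. For $T,R\ge1$ we have $\tau_T(R)\le CT/R^2$.
Suppose in addition that $d(N)\le AN^{-\beta}\log(2N)$ for all $N\ge1$, where
$A\ge1$ and $\beta\in[1,2]$. Then
\[
\tau_T(R)\le Ce^{-cR^2/T}+CAR^{-\beta}\log(2R),
\]
with constants independent of $A$ and $\beta$.
\end{lemma}

\begin{proof}
The function $F(u)=1-(1-e^{-u})/u$ is concave and vanishes at $0$. By
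\eqref{eq:uhat},
\[
1-\hat\sk_T(p)=\int F(T\lambda)\frac\lambda{\lambda_1}\dd\nu_p
\le T(1-\hat\sk_1(p))\le CT|p|^2,
\]
where the last step uses \ref{D3}. So $\sk_T$ has second moment at most $CT$,
which gives the first bound.

Let $\sk_T^0$ be the average over $[0,T]$ of the heat kernels of $\cA$ on $\R^2$.
By \eqref{eq:uhat}, \eqref{eq:Psi} and Lemma~\ref{lem:cov},
$|\hat\sk_T-\hat\sk_T^0|\le C(|p|^2+\delta(p)\ic_{|p|\le1})$ on $\R^2$. Test both
probability measures against $b(\cdot/R)$, where $b$ is smooth and
$\ic_{|x|\le1/2}\le b\le\ic_{|x|<1}$. This gives
\[
\tau_T(R)\le Ce^{-cR^2/T}+CR^{-2}
+C\int_{|p|\le1}\frac{R^2\delta(p)}{(1+R|p|)^{10}}\,\dd p .
\]
Summing over dyadic annuli proves the second bound.
\end{proof}

\subsection{A self-improving inequality}
\begin{proof}[Proof of Proposition~\ref{prop:key}\textup{(i)} and of the upper bound in \textup{(ii)}]
Fix $f$ and $\mu$, and let $T=2N^2/\mu$. The function
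$\varpi(\lambda)=\int_0^T(1-t/T)e^{-t\lambda}\dd t$ satisfies
\[
\frac1{\lambda+2/T}\le\varpi(\lambda)\le\frac1{\lambda+1/T},\qquad
\lambda\varpi(\lambda)=1-\frac1T\int_0^Te^{-t\lambda}\dd t .
\]
Consider
\[
G=X(f_N)-\frac1T\int_0^TP_tX(f_N)\dd t-\int_0^T\Big(1-\frac tT\Big)P_tX(\Lambda f_N)\dd t .
\]
Then $I:=V_N(G)=\int|\hat f_N|^2\int(\lambda-\Lambda)^2\varpi\,\dd\nu_p\dd\cc$. Hence
\[
\mathcal R_N(\mu)\le I,\qquad \cE(G)+\|G\|_2^2/T\le I .
\]
Apply Lemma~\ref{lem:loc} with $g=f_N$ and $g=T\Lambda f_N$. It shows that
\eqref{eq:ibp} holds for $G$, and that
\[
\sum_{|\ell|>R}[\partial G]_\ell^2\le CN^2\tau_T(R/2)\qquad(R\ge2MN).
\]
Put $J_0=\log^{2/3}N$. Split the lines into $|\ell|\le J_0N$ and the blocks
$JN<|\ell|\le2JN$, where $J\in\{J_0,2J_0,4J_0,\dots\}$. Use Cauchy--Schwarz in each
part. Since $J_0=o(\log N)$, \eqref{eq:size} gives, for large $N$,
\begin{equation}\label{eq:boot}
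I\le\sqrt{(c_f+o(1))\,I\log N}+C\mathsf F_N,\qquad
\mathsf F_N=N\sum_J\sqrt{J\,\tau_T(JN/2)} .
\end{equation}
Take first $\mu=1$, and two functions in $\cT$ whose Fourier transforms have no
common zero in $\frac12\le|p|\le1$. Then \eqref{eq:var} and \eqref{eq:boot} imply
\begin{equation}\label{eq:boot2}
d(N)\le CN^{-2}(\log N+\mathsf F_N)\qquad(N\ge N_0).
\end{equation}
For $N\le N_0$ we simply have $d(N)\le C$.

Let $A_\beta=1+\sup_{N\ge1}d(N)N^\beta/\log(2N)$. We now use Lemma~\ref{lem:tail}
repeatedly. Its Gaussian term contributes $o(1)$ to $\mathsf F_N$, because
$J_0^2\gg\log N$. Its first bound gives $\mathsf F_N\le CN$, so $A_1<\infty$. Both
bounds together then give
\[
\mathsf F_N\le C+CN\sum_J\min\big(J^{-1},N^{-1}\log(JN)\big)^{1/2}
\le CN^{1/2}\log^{3/2}N,
\]
so $A_{5/4}<\infty$. For $\beta\in[\frac54,2]$ the second bound is summable in $J$
by itself, and
\begin{equation}\label{eq:far}
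\mathsf F_N\le CA_\beta^{1/2}N^{1-\beta/2}\log^{1/2}N
\end{equation}
with $C$ independent of $\beta$. By \eqref{eq:boot2},
$A_{1+\beta/2}\le CA_\beta^{1/2}$. Iterating, $A_\beta$ stays bounded along a
sequence $\beta\uparrow2$. Hence $A_2<\infty$, which is (i).

For general $f$ and $\mu$, \eqref{eq:far} with $\beta=2$ gives
$\mathsf F_N=O(\log^{1/2}N)$. So \eqref{eq:boot} yields
$\limsup I/\log N\le c_f$.
\end{proof}

\section{The lower bound}\label{sec:lower}

We show that, to leading order, $\chi$ is the gradient of a quadratic function of
the height. Throughout this section
\[
g=\nabla_1f_N,\qquad n_0=\lceil\log^{10}N\rceil,\qquad n_1=\lceil N/n_0\rceil .
\]

\subsection{Linearisation of the corrector}
For $x=(\ell,y)\in F_\infty$, define the stationary field
\[
\Theta^\to(x)=\sum_{n_0\le n<n_1}\;\sum_{y'\in\omega_{\ell+n}}\bar\pp_n(y'-y)(w(y')-1).
\]
Let $\Theta^\gets$ be its mirror image, and put
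$\Theta=\frac12(\Theta^\gets-\Theta^\to)$. Martingale orthogonality and Burkholder's
inequality give
\begin{equation}\label{eq:Theta}
\E\Theta^2=\frac{1+o(1)}{4\sigma^2}\log N,\qquad
\Theta=O_*(\log^{1/2}N),\qquad\nabla_2\Theta=O_*(1/n_0).
\end{equation}

Consider real stationary fields that are linear in $\tilde h$, with Fourier
multipliers $\fs_N$. We say that they have \emph{symbol} $\fs$ if $\fs$ is bounded
and homogeneous of degree zero, and
\[
\int|\fs_N-\fs\,\ic_{1/N\le|p|\le1}|^2\,\dd\cc=o(\log N).
\]
We keep this terminology after adding an error that is bounded in $L^2$. By
Lemma~\ref{lem:cov}, two fields with symbols $\fs,\fs'$ have covariance
$(\langle\fs,\fs'\rangle+o(1))\log N$ at any one point, where
\[
\langle\fs,\fs'\rangle=(2\pi)^{-3}\int_{|p|=1}\fs\,\overline{\fs'}/\lambda_0 .
\]

\begin{lemma}\label{lem:lin}
We have $\sum_{|\ell|\le2MN}[\chi-g\Theta]_\ell^2=o(\log N)$. The field $\Theta$ has
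a real and even symbol $\fs$, with $\langle\fs,\fs\rangle=1/(4\sigma^2)$.
\end{lemma}

\begin{proof}
By \eqref{eq:rem}, reflection and $\|\nabla_1^-f_N-g\|\le C/N$, it suffices to
compare $\chi^\to$ with $g\Theta^\to$. Their difference is a sum over
$n\le3MN$ of orthogonal terms. Those with $n\notin[n_0,n_1)$ contribute at most
$C\sum q_n=O(\log\log N)$. By stationarity and the boundedness of the two-point
correlation function, each remaining term contributes at most
\[
C\|g\|^2\,\E^0|\pp_n-\bar\pp_n|_n^2+C\int\bar\pp_n(z)^2\,\|g(\cdot+(n,z))-g\|^2\dd z
\le o(1/n)+Cn/N^2 .
\]
Here we used Proposition~\ref{prop:walk}. This proves the first claim.

Next, $\Theta^\to(\ell,y)=\sum_n\Im(\kappa e_{\ell+n}-m_{\ell+n})(y+n/\bar\kappa)$.
By Lemma~\ref{lem:cond}(a), replacing $e$ by $\sL$ changes this sum by $O(1)$ in
$L^2$. The result is linear in $\tilde h$. To find its multiplier, use
\eqref{eq:arg} and
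$\int e^{ip_2y}r_\zeta(y)\dd y=2\pi i\,e^{ip_2\zeta}\ic_{p_2>0}$, and sum the
geometric series in $n$. For $p_2>0$ we get
\[
\fs^\to_N(p)=-\pi\,\frac{\kappa(e^{ip_1}-1)+ip_2}{1-e^{iz}}\,(e^{in_0z}-e^{in_1z}),
\qquad z=p_1+p_2/\bar\kappa ,
\]
and $\fs_N^\to(-p)=\overline{\fs_N^\to(p)}$. Since $\Im z=\sigma^2p_2$ and
$|1-e^{iz}|\ge c\min(1,|p|)$, we have
\[
|\fs_N^\to(p)|\le Ce^{-cn_0|p_2|}\min(1,n_1|p|).
\]
For any $a>0$, on the set where $p_2\ge a|p|$ and
$n_1^{-1}\log N\le|p|\le(n_0\log N)^{-1}$, we have uniformly
\[
\fs_N^\to(p)=\fs^\to(p)+o(1),\qquad
\fs^\to(p)=\pi\bar\kappa\,\frac{\kappa p_1+p_2}{\bar\kappa p_1+p_2}.
\]
The complement of this set and of its reflection contributes at most
$Ca\log N+o(\log N)$ to the integral defining a symbol. So $\Theta^\to$ has symbol
$\fs^\to$, extended by $\fs^\to(-p)=\overline{\fs^\to(p)}$. Reflection replaces
$\tilde h(x)$ by $-\tilde h(-x)$, so $\Theta^\gets$ has symbol $-\overline{\fs^\to}$.
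Thus $\Theta$ has symbol $\fs=-\Re\fs^\to$. Its norm is given by \eqref{eq:Theta}.
\end{proof}

\subsection{A quadratic test function}
\begin{proof}[Proof of the lower bound in Proposition~\ref{prop:key}\textup{(ii)}]
Fix real even functions $b^1,b^2\in C_c^\infty(\R^2)$, and set
\[
A^j_r(x)=\frac1r\int b^j\Big(\frac{x'-x}r\Big)\tilde\omega(\dd x'),\qquad
G_0=\frac12\int_{n_0}^{n_1}\frac{\dd r}r\int g(x)A^1_r(x)A^2_r(x)\,\dd x .
\]
Applying \eqref{eq:subg} on each of $O(r)$ lines gives $A_r^j=O_*(1)$ and
$\nabla_2A_r^j=O_*(1/r)$. As before, these bounds also hold under $\E^0$.
Truncating $g$ shows that \eqref{eq:ibp} applies to $G=G_0-\E G_0$.

\emph{The variance.} We claim that
\begin{equation}\label{eq:four}
\big|\operatorname{Cov}\big(A^1_rA^2_r(x),A^1_rA^2_r(x')\big)\big|
\le C\min(1,r^2/|x-x'|^2).
\end{equation}
It suffices to treat $s=|x-x'|\ge Cr$. The covariance is a fourth cumulant plus
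two products of covariances between the two supports. Cumulants of linear
statistics of a determinantal process are finite sums of integrals of cyclic
products of $K$ \cite{Sos}. We use $|K(x)|\le C/(1+|x|)$, and each cycle passes
between the two supports at least twice. The covariances are therefore
$O(r^2/s^2)$. In the fourth cumulant, a cycle with four passages gives
$O(r^4/s^4)$. In a cycle with two passages, the two test functions on each side
are either multiplied together or joined by a factor $K$. Each side then
integrates to $O(r)$, and the cycle gives $O(r^2/s^2)$. This proves
\eqref{eq:four}.

Since $g$ is supported on $O(N)$ lines, \eqref{eq:four} and Young's inequality give
\[
\|G\|_2\le C\int_{n_0}^{n_1}\frac{\dd r}r\,r\log^{1/2}N=o(N).
\]

\emph{The gradient.} We have
\[
\partial_{x'}G=\frac12\sum_{j=1}^2\int_{n_0}^{n_1}\frac{\dd r}{r^3}
\int g(x)\,\partial_2b^j\Big(\frac{x'-x}r\Big)A_r^{3-j}(x)\,\dd x .
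\]
This vanishes for $|\ell|>2MN$ when $N$ is large. Replacing $g(x)$ by $g(x')$ costs
$O(r/N)$ at scale $r$. So $\sum_\ell[\partial G-g\Theta_0]_\ell^2=O(1)$, where
$\Theta_0$ is a stationary field, linear in $\tilde h$, with
$\Theta_0=O_*(\log N)$ and $\nabla_2\Theta_0=O_*(1/n_0)$. Up to a negligible error
from Poisson summation, its multiplier is
$-p_2^2\int_{n_0}^{n_1}\hat b^1(rp)\hat b^2(rp)\,r\dd r$. Hence $\Theta_0$ has symbol
\[
\fs_0(p)=-p_2^2\int_0^\infty\hat b^1(rp)\hat b^2(rp)\,r\,\dd r .
\]
These symbols are dense in the real even functions in $L^2$ of the circle.
Indeed, every smooth such function that vanishes near $\{p_2=0\}$ has this form
with $\hat b^j\in C_c^\infty(\R^2\setminus\{0\})$, and these $b^j$ are limits of
compactly supported functions in the Schwartz topology.

\emph{Palm and stationary expectations.} Let $F$ be $\Theta\Theta_0$ or
$\Theta_0^2$. Then $\|F\|_2\le C\log^2N$ and $\|\nabla_2F\|_2\le Cn_0^{-1}\log^2N$.
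For $r\ge1$ we have $\E^0F=\frac\pi r\E\sum_{y\in\omega_0\cap[0,r]}F(0,y)$, and the
number of terms in this sum has variance at most $r$. So
\[
|\E^0F-\E F|\le Cr^{-1/2}\|F\|_2+Cr\|\nabla_2F\|_2 ,
\]
which is $o(1)$ for $r=n_0^{1/2}$.

\emph{Conclusion.} By \eqref{eq:ibp}, Lemma~\ref{lem:lin} and the three steps above,
\[
\frac{V_N(G)}{\log N}\to\frac{\|\partial_1f\|^2}{2\pi}\langle\fs,\fs_0\rangle,\qquad
\frac{\cE(G)+\mu N^{-2}\|G\|_2^2}{\log N}\to
\frac{\|\partial_1f\|^2}{2\pi}\langle\fs_0,\fs_0\rangle .
\]
Insert $G$ in \eqref{eq:var} and let $\fs_0\to\fs$, which is possible because $\fs$
is real and even. We obtain
\[
\liminf_{N\to\infty}\frac{\mathcal R_N(\mu)}{\log N}
\ge\frac{\|\partial_1f\|^2}{2\pi}\langle\fs,\fs\rangle=c_f .\qedhere
\]
\end{proof}

\appendix
\section{Computing the structure factor}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:cov}]
We have $|\theta(k)|^2=1+\sigma^2(k^2-1)$. For $\ell\ne-1$, the integral of
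$|\theta|^\ell$ over the domain in \eqref{eq:K} is therefore $O(1/(1+|\ell|))$. The
kernel $K(-1,\cdot)$ is bounded, since $1/\theta(k)=1/(i\sigma k)+O(k^{-2})$. On
the same domain, $\theta^\ell$ has total variation bounded uniformly in $\ell$. So
integration by parts gives $|K(\ell,y)|\le C/|y|$. This proves the bound on $K$.

The covariance measure of $\omega$ is $\pi^{-1}\delta_0-K(x)K(-x)$. By
\eqref{eq:K}, for $\ell\ge0$ its Fourier transform in $y$ at frequency $q>0$ is
\[
\frac1{2\pi}\int_{\max(-1,1-q)}^1\Big(\frac{\theta(k)}{\theta(k+q)}\Big)^\ell\dd k .
\]
For $-\ell$ it is the complex conjugate. Summing over $\ell$ produces a Poisson
kernel, so $\tilde\omega$ has spectral density
\[
s(p_1,q)=\frac1{2\pi}\int_{\max(-1,1-q)}^1
\frac{|\theta(k+q)|^2-|\theta(k)|^2}{|\theta(k+q)-e^{-ip_1}\theta(k)|^2}\,\dd k ,
\qquad \int_{-\pi}^\pi s\,\dd p_1=\min(q,2).
\]
By \eqref{eq:mom} and \eqref{eq:arg}, the vertical Poisson averages of
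$\nabla\tilde h$ tend to zero in $L^2$. So the spectral measure of $\nabla\tilde h$
does not charge $\{p_2=0\}$. The formula for $\E X(f)^2$ follows, with
$\lambda_1=p_2^2/(2\pi s)$, and so does the bound for $|p_2|>1$.

For $0<q\le1$, the substitution $k=u-q/2$ gives
\[
s(p_1,q)=\frac{\sigma^2q}\pi\int_{1-q/2}^{1+q/2}
\frac{u\,\dd u}{|2\sin(p_1/2)\theta(u)+\sigma q\cos(p_1/2)|^2}.
\]
Here $\Im\theta(u)\ge\sigma/2$. So the denominator is comparable to $|p|^2$, and its
first two derivatives in $u$ are $O(|p|^2)$. At $u=1$ it equals
$\sigma^2|\kappa p_1+q|^2(1+O(|p|^2))$, and $|\kappa p_1+q|^2=2\lambda_0(p)$. The
midpoint rule has relative error $O(q^2)$. Hence $\lambda_1\asymp|p|^2$ and
$\lambda_1=\lambda_0(1+O(|p|^2))$.
\end{proof}

\end{document}
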